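\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\Lad}{\mathsf{Ladder}}
\newcommand{\Sleep}{\ensuremath{\mathtt{sleep}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\osc}{osc}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[The wake chain of activated random walk]{The mixing transition for the wake chain of\\ activated random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The wake chain of activated random walk on a torus of side $L$ repeatedly wakes every particle and lets the system stabilize. Levine and Silvestri conjectured that it passes from slow to instantaneous mixing at the critical density of the infinite lattice. We establish this transition in every dimension and for every sleep rate. Below the critical density the worst-case mixing time is at least of order $L^2$, and above it the chain mixes in one step.
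\end{abstract}

\maketitle

\section{Introduction}

Bak, Tang, and Wiesenfeld proposed \emph{self-organized criticality} as the reason that many slowly driven systems look critical although nothing has been tuned \cite{BTW87}. For a sandpile model to support this explanation, the state it reaches should not depend on how it was prepared. The abelian sandpile fails this test, since it retains a memory of its initial condition \cite{FLW10}. Models with random dynamics are expected to forget, and the point at which they begin to do so is expected to be the critical density of a conventional phase transition \cite{DMVZ00,LS24}.

The most studied such model is \emph{activated random walk} (ARW). Its particles are either active or sleeping. An active particle jumps to a uniformly chosen neighbor at rate $1$, and if it has its site to itself it falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle stays put until another particle arrives and wakes it. On $\ZZ^d$ there is a critical density $\rho_c=\rho_c(d,\lambda)$ such that an ergodic configuration of active particles fixates if its density is below $\rho_c$ and stays active if its density is above $\rho_c$ \cite{RS12,RSZ19}. It is known that $0<\rho_c<1$; see \cite{Rol20,AFG24}.

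Levine and Silvestri introduced a Markov chain that measures how fast ARW forgets \cite[Section~7]{LS24}. Let $\TT=(\ZZ/L\ZZ)^d$ with $L\geq3$. A configuration $\eta$ of $N\leq L^d$ active particles on $\TT$ eventually reaches a random configuration $\Stab(\eta)$ in which all particles sleep. The \emph{wake chain} has the configurations of $N$ sleeping particles as its states. In one step it wakes all the particles and stabilizes. We write $P$ for its transition kernel and $\nu$ for its stationary distribution. Levine and Silvestri made three conjectures about it \cite[Conjectures~23--25]{LS24}:
\begin{itemize}
\item Above $\rho_c$, the measure $\nu$ is close to the law of the \emph{free chain} at time $N$. This is the state obtained by adding $N$ particles to the empty torus at uniformly random sites, stabilizing after each one.
\item Above $\rho_c$, the law of $\Stab(\eta)$ depends asymptotically on $\eta$ only through $N$.
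\item The wake chain mixes in one step above $\rho_c$ and needs order $L^2$ steps below $\rho_c$.
\end{itemize}

They observed that the supercritical statements follow by coupling whenever stabilization takes exponentially long. This is known at sufficiently high density or low sleep rate \cite{BGHR19,FG24,AFG24}. In dimension one, Hoffman, Johnson, and Junge proved exponentially slow stabilization all the way down to $\rho_c$, as part of their proof of the density conjecture \cite{HJJ24a}. The other results we know of that locate a finite-volume transition on the lattice exactly at $\rho_c$ are also one-dimensional. They include the hockey-stick theorem \cite{HJJ24b,For25}, cutoff for the driven-dissipative chain \cite{HJJM25}, and the analysis of its stationary state in \cite{JJM26}. We know of no earlier lower bound on the mixing time of the wake chain in any dimension. One difficulty is that such a bound must control order $L^2$ successive stabilizations, each starting from a configuration of unknown law.

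We prove that the transition occurs at $\rho_c$ for all $d\geq1$ and $\lambda>0$. Constants may depend on $d$ and $\lambda$ throughout. We begin above the critical density.

\begin{thm}\label{thm:dense}
Let $\rho>\rho_c$. There are $c,C>0$ such that for any configurations $\eta,\eta'$ of active particles on $\TT$ with the same number $N\in[\rho L^d,L^d]$ of particles,
\[
\dtv\bigl(\Stab(\eta),\Stab(\eta')\bigr)\leq C\exp\bigl(-cL^{1/20}\bigr).
\]
\end{thm}

\begin{cor}\label{cor:fast}
Let $\rho>\rho_c$ and $N\in[\rho L^d,L^d]$. Then $P(\eta,\cdot)$ is within total variation distance $C\exp(-cL^{1/20})$ of $\nu$ for every state $\eta$. So is the law of the free chain at time $N$.
\end{cor}

For the subcritical statement, let $\Delta$ be the discrete Laplacian, normalized as in Appendix~\ref{sec:notation}. If $\eta\colon\TT\to\{0,1\}$ has $N$ particles, its \emph{potential} $\psi_\eta$ is the solution of
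\[
\eta+\Delta\psi_\eta=N/L^d,\qquad \min\psi_\eta=0.
\]
We always have $\max\psi_\eta\leq CL^2$, and the maximum is of order $L^2$ when $\eta$ is macroscopically nonuniform.

\begin{thm}\label{thm:slow}
Let $0<\rho<\rho_c$. There is $c>0$ with the following property. If $a\in(0,1]$ and $\eta_L$ are states with at most $\rho L^d$ particles and $\max\psi_{\eta_L}\geq aL^2$, then
\[
\liminf_{L\to\infty}\,\dtv\bigl(P^{\floor{caL^2}}(\eta_L,\cdot),\,\nu\bigr)\geq\tfrac12 .
\]
In particular, the wake chain with $\floor{\rho L^d}$ particles has mixing time $\Omega(L^2)$.
\end{thm}

Here the mixing time is the first time at which the distance to $\nu$ is at most $1/4$ from every state. Theorem~\ref{thm:dense} and Corollary~\ref{cor:fast} prove Conjectures~23 and~24 of \cite{LS24} and the supercritical half of Conjecture~25. Theorem~\ref{thm:slow} proves the subcritical half for this usual notion of mixing time, and from every macroscopically nonuniform start. Conjecture~25 is worded for each starting state separately, and we do not prove the lower bound from macroscopically uniform states.

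The proofs use the sitewise representation, in which particles follow random instructions stacked at the sites and an \emph{odometer} records how many are used at each site. An odometer is \emph{stable} if it leaves at most one particle at each site whose last instruction is \Sleep, and at most zero elsewhere. By the least-action principle, every stable odometer bounds the true odometer $m_\eta$ from above. We call a sequence of stable odometers $\beta_1<\dots<\beta_n$, strictly increasing at every site, a \emph{ladder of length $n$}. The wake chain climbs at most one rung of a ladder per step. Our theorems therefore come down to the following two propositions, which say that stable odometers are plentiful below $\rho_c$ and scarce above it.

\begin{prop}\label{prop:ladder}
Let $\rho<\rho_c$ and $R>0$. There is $C_*>0$ with the following property. Suppose that $\sigma\colon\TT\to\ZZ$ and $\psi\colon\TT\to[0,RL^2]$ satisfy $\sigma+\Delta\psi\leq\rho$, and let $1\leq t\leq L^2$. With probability $1-o(1)$, there is a ladder $\beta_1<\dots<\beta_t$ for $\sigma$ with
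\[
\beta_t\leq\psi+C_*t+o(L^2).
\]
The error terms are uniform in $\sigma$, $\psi$, and $t$.
\end{prop}

\begin{prop}\label{prop:none}
Let $\rho>\rho_c$ and $R>0$. There are $c,C>0$ such that for every configuration $\eta\colon\TT\to\{0,1\}$ of at least $\rho L^d$ active particles,
\[
\P\bigl(\max m_\eta\leq RL^2\bigr)\leq C\exp\bigl(-cL^{1/20}\bigr).
\]
\end{prop}

Both rest on the idea that Hoffman, Johnson, and Junge used for the hockey-stick conjecture \cite{HJJ24b}. Instead of one stable odometer that is accurate everywhere, they build a separate one for each endpoint of an interval. Each lives on an enlarged interval, is accurate at its own endpoint, and uses a little spare density to grow far too large elsewhere. We build one such odometer for each location and each height. It is accurate near the center of a box and very large on the boundary of the box. Because of this excess, the minimum of these odometers is stable everywhere. Their construction uses layer percolation, which is one-dimensional. Ours takes its local odometers from the previous step of an induction on scales.

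Several other ingredients have precedents. Dirr, Dondl, and Scheutzow glue local supersolutions by taking a minimum in their work on pinned interfaces \cite{DDS11}, and comparison with paraboloids is central to the work of Pegden and Smart on the abelian sandpile \cite{PS13}. Toppling one configuration until it lies below another is due to Rolla, Sidoravicius, and Zindy \cite{RSZ19}. Proposition~\ref{prop:none} ends with a union bound over coarse descriptions of the odometer, a strategy used in \cite{BGH18}. To keep the descriptions few we use quantitative differentiation in the style of \cite{Dor85} and the entropy count of \cite{KT59}.

Section~\ref{sec:main} derives the theorems from the propositions, which are proved in Sections~\ref{sec:ladder} and~\ref{sec:none}. Appendix~\ref{sec:notation} contains the definitions. Appendix~\ref{sec:tools} states the results we quote and proves four short lemmas used throughout.

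\section{Proof of the mixing transition}\label{sec:main}

We will often use Lemma~\ref{lem:noise}. It says that executing an odometer $u$ changes a configuration by $\Delta(u+Z_u)$, where the random correction $Z_u$ is very unlikely to exceed $L^{8/5}$ while $u=O(L^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
It is legal to topple sites holding two or more particles until none remain. This ends almost surely and leaves all particles active. By the abelian property, the law of $\Stab(\eta)$ is thus a mixture of such laws for $\{0,1\}$-valued configurations. We may therefore assume that $\eta$ and $\eta'$ are $\{0,1\}$-valued.

We have $\eta+\Delta(\psi_\eta-\psi_{\eta'})=\eta'$. By Lemma~\ref{lem:steer}, there is an exploration whose odometer $g$ satisfies $\eta^g=\eta'$ and $g\leq C_0L^2$, except with probability $C\exp(-cL^{1/5})$.

Next we show that $\min m_\eta>C_0L^2$ is likely. Stabilize $\eta$, always toppling a doubly occupied site if there is one, so that no site ever holds more than two particles. Let $u$ be the odometer at the first moment its maximum exceeds $RL^2$. By Proposition~\ref{prop:none} and Lemma~\ref{lem:noise}, except with probability $C\exp(-cL^{1/20})$, this moment occurs and $\abs{Z_u}\leq L^{8/5}$. Since $\abs{\Delta(u+Z_u)}\leq2$, the oscillation of $u$ is at most $C'L^2$, with $C'$ independent of $R$. Taking $R=C_0+C'$ gives $m_\eta\geq u>C_0L^2$.

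Let $m'$ be the true odometer of $\eta'$ for the instructions above $g$, which have the original law. Suppose that $\eta^g=\eta'$ and $g<m_\eta$. By (S3) in Appendix~\ref{sec:notation}, $m_\eta-g$ is stable for $\eta'$ and $g+m'$ is stable for $\eta$. Applying the least-action principle (Lemma~\ref{lem:lap}) twice gives $m_\eta=g+m'$. The two stabilizations then end in the same configuration.
\end{proof}

The wake chain is irreducible and aperiodic, because one step can leave the state unchanged or move any one particle to an adjacent empty site. Hence $\nu$ is unique and is invariant under the automorphisms of $\TT$.

\begin{proof}[Proof of Corollary~\ref{cor:fast}]
The measures $P(\eta,\cdot)$ and $\nu=\nu P$ are mixtures of laws of stabilizations of $N$ active particles. By the abelian property, so is the law of the free chain at time $N$. Now apply Theorem~\ref{thm:dense}.
\end{proof}

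For the lower bound, note that flattening $\eta$ requires an odometer of at least about $\psi_\eta$. A fixed fraction less than this is already enough to bring the density below $\rho_c$, and from there on the chain is held back by a ladder.

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Write $\eta=\eta_L$ and $\psi=\psi_\eta$, and let $\theta=(\rho_c-\rho)/2$. Then
\[
\eta+\Delta\bigl((1-\theta)\psi\bigr)=\theta\eta+(1-\theta)N/L^d\leq\rho+\theta<\rho_c.
\]
Let $C_*$ be the constant of Proposition~\ref{prop:ladder} at density $\rho+\theta$. Set $c=\min(1,\theta/(2C_*))$ and $t=\floor{caL^2}$. Let $\xi$ be the state after $t$ steps and $u$ the total odometer of these steps. By Proposition~\ref{prop:ladder} and Lemmas~\ref{lem:lap}(b) and~\ref{lem:noise}, with probability $1-o(1)$,
\[
0\leq u\leq(1-\theta)\psi+C_*t+o(L^2)\qquad\text{and}\qquad\abs{Z_u}\leq L^{8/5}.
\]
Since $\xi=\eta+\Delta(u+Z_u)$, the potential $\psi_\xi$ differs from $\psi-u-Z_u$ by a constant. Let $x$ maximize $\psi$ and let $y$ minimize it. With probability $1-o(1)$,
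\[
\psi_\xi(x)-\psi_\xi(y)\geq\theta\psi(x)-C_*t-o(L^2)\geq\tfrac12\theta aL^2-o(L^2)>0.
\]
The automorphism $z\mapsto x+y-z$ exchanges $x$ and $y$. So the event $\{\psi_\xi(x)>\psi_\xi(y)\}$ has probability at most $1/2$ under $\nu$, which proves the first claim.

For the second, let $\eta$ occupy the first $\floor{\rho L^d}$ sites of $\{0,\dots,L-1\}^d$ in lexicographic order. The function $\varphi(x)=e^{2\pi ix_1/L}$ satisfies $\Delta\varphi=-\mu\varphi$ with $0<\mu\leq C/L^2$. Hence
\[
\Bigl(\frac{\sin\pi\rho}{\pi}+o(1)\Bigr)L^d=\abs[\Big]{\sum_x\varphi(x)\eta(x)}=\mu\abs[\Big]{\sum_x\varphi(x)\psi_\eta(x)}\leq CL^{d-2}\max\psi_\eta .
\]
Thus the first claim applies to $\eta$ for some $a>0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:ladder}}\label{sec:ladder}

We formulate a statement about ladders in a box and show that it passes from one scale to the next, with a summable loss of density and of rungs. We then check it at an initial scale.

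Set $A=\ceil{4d(1+\lambda)}+3$ and $B=6d+17$. Given positive integers $K$ and $\ell$, put $H=\ell^2/K^3$. Call a signed configuration $\sigma$ on the box $Q_\ell$ \emph{$\rho$-light} if $\sigma+\Delta\psi\leq\rho$ on $Q_\ell^\circ$ for some $\psi\colon Q_\ell\to[0,\ell^{8/5}]$. Our inductive statement is the following.

\begin{quote}
$\Lad(K,\ell,\rho,n)$: each $\rho$-light $\sigma$ has, with probability at least $1-K^{-B}$, a ladder of length $n$ on $Q_\ell$ that is bounded by $H$.
\end{quote}

It remains true if $\rho$ is decreased. We call $(K,\ell)$ \emph{admissible} if $K\geq K_*$ and $\ell\geq K^{100}$. Here $K_*$ is a large constant depending only on $d$ and $\lambda$, and we use its size below without comment.

\begin{lemma}\label{lem:glue}
Let $(K,\ell)$ be admissible and assume $\Lad(K,\ell,\rho,n)$. Let $D$ be a domain of size between $K\ell$ and $2K^2\ell$. Suppose that $\sigma$ and $\psi\colon D\to[0,K^5\ell^2]$ satisfy
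\[
\sigma+\Delta\psi\leq\rho-4K^{-3}\quad\text{on }D^\circ,
\]
and let $J$ be an integer with $A<J\leq K^8$. With probability at least $1-(2K)^{-B}$, there is a ladder for $\sigma$ on $D$ of length $(J-A)n$ lying between $\psi$ and $\psi+J(1+2/K)H$.
\end{lemma}

\begin{proof}
If $D$ is a box, extend $\psi$ by zero to $\ZZ^d$, and give $\sigma$ values off $D^\circ$ so negative that the hypothesis holds everywhere. Put
\[
\delta=4K^{-3},\qquad H'=(1+2/K)H,\qquad b=\floor[\big]{\ell/\sqrt{4d(1+\lambda)K}}.
\]
The paraboloid $q(x)=(1+\lambda)\abs{x}^2$ has $\Delta q=1$, and
\begin{equation}\label{eq:bowl}
\delta q\leq H/K\text{ on }Q_b,\qquad \delta q\geq4H\text{ on }\partial Q_\ell,\qquad \delta q\leq(A-3)H\text{ on }Q_\ell .
\end{equation}
Choose $S\subseteq D$ with $\abs{S}\leq K^{3d}$ such that the boxes $z+Q_b$, $z\in S$, cover $D$. For $z\in S$ and $0\leq j<J$, define an odometer on $z+Q_\ell$ by
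\[
g_{z,j}=\ceil[\big]{\psi+jH'+\delta q(\cdot-z)}.
\]
It is at most $4K^5\ell^2\leq\ell^{21/10}$.

\emph{Local ladders.} Write $g=g_{z,j}$. Call $(z,j)$ \emph{noisy} if the correction $Z_g$ on $z+Q_\ell$ exceeds $\ell^{8/5}/4$ in absolute value somewhere. By Lemma~\ref{lem:noise}, this has probability at most $C\ell^d\exp(-c\ell^{1/10})$. If $(z,j)$ is not noisy, then
\[
\widetilde\psi=\psi+jH'+\delta q(\cdot-z)-g-Z_g+\ell^{8/5}/2
\]
takes values in $[0,\ell^{8/5}]$, and $\sigma^g+\Delta\widetilde\psi=\sigma+\Delta\psi+\delta\leq\rho$. So $\sigma^g$ is $\rho$-light on $z+Q_\ell$.

Call $(z,j)$ \emph{bad} if it is not noisy and $\sigma^g$ has no ladder of length $n$ bounded by $H$ for the instructions above $g$. Call layer $j$ bad if $(z,j)$ is bad for some $z$. Let $\mathcal G_j$ be generated by the first $\ceil{\psi(x)+jH'}$ instructions at every site $x$. The instructions above $g$ in $z+Q_\ell$ are independent of all the others, so
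\[
\P(\text{layer $j$ is bad}\mid\mathcal G_j)\leq K^{3d-B}.
\]
By \eqref{eq:bowl}, the event that layer $j$ is bad belongs to $\mathcal G_{j+A}$. If more than $A$ layers are bad, then two bad layers have indices differing by at least $A$. This has probability at most $J^2K^{6d-2B}\leq K^{-B-1}$. Hence, with probability at least $1-(2K)^{-B}$, no pair is noisy and at most $A$ layers are bad. Assume this from now on.

\emph{Gluing.} Fix a layer $j$ that is not bad. For each $z\in S$, add $g_{z,j}$ to the local ladder. By (S3), this gives a ladder $\beta_1^z<\dots<\beta_n^z$ for $\sigma$ on $z+Q_\ell$ lying between $g_{z,j}$ and $g_{z,j}+H$. For $x\in D$, set
\[
\beta_i(x)=\min\bigl\{\beta_i^z(x)\colon z\in S,\ x\in z+Q_\ell\bigr\}.
\]
Then $\beta_1<\dots<\beta_n$. Using a center $z$ with $x\in z+Q_b$, we find that
\begin{equation}\label{eq:layer}
\psi+jH'\leq\beta_i\leq\psi+jH'+H/K+1+H<\psi+(j+1)H'.
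\end{equation}
On the other hand, $\beta_i^z\geq\psi+jH'+4H$ on the boundary of $z+Q_\ell$. So the minimum at $x\in D^\circ$ is attained by a center $z$ whose box contains $x$ in its interior. For this $z$ we have $\beta_i(x)=\beta_i^z(x)$, and $\beta_i\leq\beta_i^z$ at the neighbors of $x$. By (S2), $\beta_i$ is stable on $D$. Finally, \eqref{eq:layer} shows that the ladders from different layers can be concatenated.
\end{proof}

Given an admissible pair $(K,\ell)$, define
\[
K_k=2^kK,\qquad \ell_0=\ell,\qquad \ell_{k+1}=K_k\ell_k,\qquad H_k=\ell_k^2/K_k^3 .
\]
Every pair $(K_k,\ell_k)$ is admissible, and $H_{k+1}=K_k^2H_k/8$.

\begin{lemma}\label{lem:iterate}
If $(K,\ell)$ is admissible and $\Lad(K,\ell,\rho,1)$ holds, then for every $k$ we have $\Lad(K_k,\ell_k,\rho-5K^{-3},n_k)$ for some integer $n_k\geq H_k/(2H_0)$.
\end{lemma}

\begin{proof}
Let $\rho_0=\rho$ and $n_0=1$. Assume $\Lad(K_k,\ell_k,\rho_k,n_k)$ and put $\rho_{k+1}=\rho_k-4K_k^{-3}$. A $\rho_{k+1}$-light configuration on $Q_{\ell_{k+1}}$ comes with a function $\psi$ satisfying $0\leq\psi\leq\ell_{k+1}^{8/5}\leq H_{k+1}/K_k$. Apply Lemma~\ref{lem:glue} with
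\[
J=\floor[\bigg]{\frac{(1-1/K_k)H_{k+1}}{(1+2/K_k)H_k}}.
\]
The resulting ladder is bounded by $H_{k+1}$. This proves $\Lad(K_{k+1},\ell_{k+1},\rho_{k+1},n_{k+1})$ with
\[
n_{k+1}=(J-A)n_k\geq\Bigl(1-\frac5{K_k}\Bigr)\frac{H_{k+1}}{H_k}\,n_k .
\]
To finish, note that $\sum_k4K_k^{-3}\leq5K^{-3}$ and $\prod_k(1-5/K_k)\geq1/2$.
\end{proof}

To start the induction, it suffices to find a single configuration that is dense enough and is likely to have a small stable odometer. Call a signed configuration $\sigma'$ on $Q_\ell$ \emph{$(\rho,\epsilon)$-heavy} if $\sigma'+\Delta\psi'\geq\rho$ on $Q_\ell^\circ$ for some $\psi'$ with $\osc\psi'\leq\epsilon\ell^2$.

\begin{lemma}\label{lem:transfer}
Let $K\geq K_*$ and $\epsilon=K^{-B}/4$, and let $\ell$ be sufficiently large in terms of $K$. Suppose that some $(\rho,\epsilon)$-heavy $\sigma'$ has a stable odometer on $Q_\ell$ bounded by $\epsilon\ell^2$ with probability at least $1-\epsilon$. Then $\Lad(K,\ell,\rho,1)$ holds.
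\end{lemma}

\begin{proof}
If $\sigma$ is $\rho$-light, then $\sigma+\Delta(\psi-\psi')\leq\sigma'$. By Lemma~\ref{lem:steer}, with probability at least $1-\epsilon$ an exploration yields $g\leq2\epsilon\ell^2$ with $\sigma^g\leq\sigma'$. With probability at least $1-\epsilon$, the instructions above $g$ admit a stable odometer $w\leq\epsilon\ell^2$ for $\sigma'$. By (S1) and (S3), the odometer $g+w$ is stable for $\sigma$. It is at most $3\epsilon\ell^2\leq H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ladder}]
Choose $\rho'\in(0,\rho_c)$ and $K\geq K_*$ with $\rho\leq\rho'-9K^{-3}$. Let $\sigma'$ be an i.i.d.\ Bernoulli$(\rho')$ configuration of active particles on $\ZZ^d$, and let $V=Q_\ell^\circ$. We claim that its true odometer in $V$ satisfies
\begin{equation}\label{eq:small}
\ell^{-2}\max m_V\to0\quad\text{in probability as }\ell\to\infty.
\end{equation}

While $V$ is being stabilized, let $u$ be the current odometer and let $U=u+Z_u$, extended by zero off $V$. Then $\Delta U\geq-1$ on $V$, so $U\leq C\ell^2$. Apply Lemma~\ref{lem:noise} with $M=2C\ell^2$. With probability $1-o(1)$, the odometer stays below $M$ and $\abs{Z_u}\leq\ell^{8/5}$ throughout. Consider the final $U$. Its positive part satisfies $\Delta U^+\geq-1$ on all of $\ZZ^d$, so for every $s>0$,
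\[
U^+\leq s+e^{s\Delta}U^+\leq s+Cs^{-d/2}\sum_xU^+(x).
\]
By (F2), $m_V$ is at most the infinite-volume odometer $m$, which is stationary and finite. Hence
\[
\sum_xU^+(x)\leq2\ell^{8/5}\abs{V}+C\ell^2\,\#\{x\in V\colon m(x)>\ell\}=o(\ell^{d+2})
\]
in probability. Taking $s$ to be an arbitrarily small multiple of $\ell^2$ proves \eqref{eq:small}.

By \eqref{eq:small}, Lemma~\ref{lem:bernoulli}, and Fubini's theorem, for large $\ell$ some realization of $\sigma'$ satisfies the hypothesis of Lemma~\ref{lem:transfer} at density $\rho'$. Fix such an $\ell\geq K^{100}$. Lemma~\ref{lem:iterate} then gives $\Lad(K_k,\ell_k,\rho'-5K^{-3},n_k)$ for all $k$.

Given a large $L$, choose $k$ with $\ell_{k+1}\leq L<\ell_{k+2}$. Then $K_k\ell_k\leq L\leq2K_k^2\ell_k$, and $k\to\infty$ as $L\to\infty$. Put $J=\ceil{t/n_k}+A$. For large $L$,
\[
\psi\leq4RK_k^4\ell_k^2\leq K_k^5\ell_k^2\qquad\text{and}\qquad J\leq8H_0K_k^7+A+1\leq K_k^8 .
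\]
So Lemma~\ref{lem:glue} applies on $\TT$. With probability at least $1-(2K_k)^{-B}$, it gives a ladder of length at least $t$ bounded by
\[
\psi+2JH_k\leq\psi+4H_0t+2(A+1)H_k .
\]
Since $H_k\leq K_k^{-5}L^2$, the proposition holds with $C_*=4H_0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:none}}\label{sec:none}

We first use the construction of the last section in the contrapositive. If a supercritical configuration were very likely to have a small stable odometer in even one large box, then a supercritical system on $\ZZ^d$ would fixate.

\begin{lemma}\label{lem:obstruction}
Let $\rho_c<\rho\leq1$. There is $\epsilon>0$ such that for all sufficiently large $\ell$, each $(\rho,\epsilon)$-heavy configuration on $Q_\ell$ has a stable odometer bounded by $\epsilon\ell^2$ with probability less than $1-\epsilon$.
\end{lemma}

\begin{proof}
Choose $K\geq K_*$ with $\rho-2/K>\rho_c$, and let $\epsilon=K^{-B}/4$. Suppose that the conclusion fails for some $\ell\geq K^{100}$ large enough for Lemma~\ref{lem:transfer}. By Lemmas~\ref{lem:transfer} and~\ref{lem:iterate}, we have $\Lad(K_k,\ell_k,\rho-5K^{-3},n_k)$ for all $k$.

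Let $\sigma$ be i.i.d.\ Bernoulli$(\rho-2/K)$ on $\ZZ^d$, and let $D_k=Q_{\ell_{k+1}}$. By Lemma~\ref{lem:bernoulli}, outside an event whose probability is summable in $k$, there is $\psi_k\colon D_k\to[0,\ell_{k+1}^{8/5}]$ with $\sigma+\Delta\psi_k=\rho-2/K$. Then
\[
\sigma+\Delta(\psi_k+q/K_k)\leq\rho-1/K\leq\rho-9K^{-3}.
\]
Condition on $\sigma$ and apply Lemma~\ref{lem:glue} on $D_k$ with $\psi=\psi_k+q/K_k$ and $J=A+1$. By the Borel--Cantelli lemma, almost surely there is $k_0$ such that for all $k\geq k_0$ there is a stable odometer $\beta_k$ on $D_k$ with
\[
\frac q{K_k}\leq\beta_k\leq\frac q{K_k}+\ell_{k+1}^{8/5}+2(A+1)H_k\leq\frac{q+\ell_k^2}{K_k}.
\]
On $\partial D_{k-1}$ we have $q\geq\ell_k^2$. Thus $\beta_k\leq q/K_{k-1}\leq\beta_{k-1}$ there for all $k>k_0$.

Let $V$ be any finite set. For large $k$ the true odometer $m_V$ vanishes on $\partial D_k$, so $m_V\leq\beta_k$ on $D_k$ by Lemma~\ref{lem:lap}(a). Then $m_V\leq\beta_{k-1}$ on $\partial D_{k-1}$, and hence on $D_{k-1}$. Continuing downward gives $m_V(0)\leq\beta_{k_0}(0)$. This bound does not depend on $V$, which contradicts (F2) because $\rho-2/K>\rho_c$.
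\end{proof}

This lemma gives only a small chance of failure in each box, and the true odometer might pass through each box at a favorable height. To rule this out, we show that at a well-chosen scale the odometer has very few possible shapes compared with the number of boxes.

Let $\Lambda$ be the set of powers of two in $[L^{1-1/(10d)},L^{1-1/(20d)}]$, and let $k$ be a power of two. For $\ell\in\Lambda$, an \emph{$\ell$-block} is a cube $x+\{0,\dots,k\ell-1\}^d$ with $x\in k\ell\ZZ^d$ that is contained in $\{0,\dots,L-1\}^d$. There are $n_\ell=\floor{L/(k\ell)}^d$ of them.

\begin{lemma}\label{lem:net}
There is $C_1$, depending only on $d$ and $\lambda$, with the following property. Let $\delta\in(0,1/2]$ and $\epsilon,R>0$. Let $k$ be sufficiently large in terms of $\delta$ and $\epsilon$, and then let $L$ be sufficiently large. There are families $\mathcal F_\ell$, for $\ell\in\Lambda$, each consisting of at most $\exp(C_1n_\ell)$ functions $\TT\to[-3RL^2,3RL^2]$, such that the following holds. Whenever $\abs W\leq RL^2$ and $\abs{\Delta W}\leq1$ on $\TT$, there are $\ell\in\Lambda$ and $f\in\mathcal F_\ell$ for which
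\begin{equation}\label{eq:approx}
\Delta f\geq-\delta\qquad\text{and}\qquad\abs{W-f}\leq\epsilon\ell^2/10
\end{equation}
throughout at least $\delta n_\ell/16$ of the $\ell$-blocks.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $d$ and $\lambda$. For $\ell\in\Lambda$, write $s=k\ell$ and $r=k^4\ell$.

\emph{Smoothing.} Let $W_r=(2e^{r^2\Delta}-e^{2r^2\Delta})W$. Then $\abs{W_r}\leq3RL^2$ and $\abs{\Delta W_r}\leq3$. We have the identities
\[
\nabla^3e^{\tau\Delta}W=-\int_\tau^\infty\nabla^3e^{t\Delta}\Delta W\,dt,\qquad W-e^{\tau\Delta}W=-\int_0^\tau e^{t\Delta}\Delta W\,dt.
\]
Together with (F3), they give
\begin{equation}\label{eq:smooth}
\abs{\nabla^3W_r}\leq C/r,\qquad\abs{\nabla(W-W_r)}\leq Cr .
\end{equation}
Also $W-W_r=(1-e^{r^2\Delta})^2W$. On an eigenspace of $-\Delta$ with eigenvalue $\mu>0$, the function $r^{-2}(W-W_r)$ is therefore $-\Delta W$ multiplied by
\[
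\frac{(1-e^{-r^2\mu})^2}{r^2\mu}\leq\min\Bigl(r^2\mu,\frac1{r^2\mu}\Bigr).
\]
The squares of these numbers have a bounded sum over dyadic $r$. By Parseval's identity,
\begin{equation}\label{eq:square}
\sum_{\ell\in\Lambda}r^{-4}\sum_x\bigl(W(x)-W_r(x)\bigr)^2\leq CL^d .
\end{equation}

\emph{Choice of scale.} Call a block \emph{rough} if $\abs{W-W_r}>\epsilon\ell^2/20$ at one of its sites. By \eqref{eq:smooth}, we then have $\abs{W-W_r}>\epsilon\ell^2/40$ on a fraction of the block that is bounded below in terms of $k$ and $\epsilon$. So each rough block contributes at least $c(k,\epsilon)s^d$ to \eqref{eq:square}. Since $\abs\Lambda\to\infty$, for large $L$ there is $\ell\in\Lambda$ with at most $\delta n_\ell/16$ rough blocks.

The function $\Delta W_r$ has mean zero and is at most $3$. It is therefore at least $-\delta/2$ on at least a fraction $\delta/7$ of the torus. The blocks cover all but a fraction $o(1)$ of the torus, so at least $\delta n_\ell/8$ blocks contain such a site. Using \eqref{eq:smooth} again, we find at least $\delta n_\ell/16$ blocks throughout which
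\begin{equation}\label{eq:goodblocks}
\Delta W_r\geq-\delta/2-C/k^3\qquad\text{and}\qquad\abs{W-W_r}\leq\epsilon\ell^2/20 .
\end{equation}

\emph{Counting.} Consider all $f$ on $\TT$ with $\abs f\leq3RL^2$ that satisfy the first bound in \eqref{eq:smooth}, viewed as periodic functions on $\ZZ^d$. Let $\omega=s^3/r=\ell^2/k$. The \emph{record} of $f$ is the list of integers $\floor{f(x)/\omega}$ for $x\in s\ZZ^d\cap[0,L+3s]^d$. Let $\mathcal F_\ell$ contain one such function for each record that occurs.

Third differences of $f$ with step $s$ are at most $C\omega$ in absolute value. Along a grid line in the first coordinate direction, each entry of the record thus has at most $C$ possible values given the previous three. Hence, for large $L$,
\[
\log\abs{\mathcal F_\ell}\leq C(L/s)^d+C(L/s)^{d-1}\log(6RL^2+2)\leq C_1n_\ell .
\]

Let $h$ be the difference of two functions with the same record. On any segment of length $2s$ parallel to an axis, $h$ differs from a quadratic polynomial by at most $C\omega$, and their second differences differ by at most $C\omega/s^2$. A quadratic is controlled by its values at the ends and midpoint of the segment. So if $\abs h\leq C\omega$ at these three points, then on the whole segment $\abs h\leq C\omega$ and the second differences of $h$ are at most $C\omega/s^2$ in absolute value. Start from $\abs h\leq\omega$ on the grid and apply this one coordinate at a time to get $\abs h\leq C\ell^2/k$ everywhere. Applying it once more in each direction gives $\abs{\Delta h}\leq C/k^3$.

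Let $f\in\mathcal F_\ell$ have the same record as $W_r$. For large $k$, these bounds and \eqref{eq:goodblocks} imply \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:none}]
We may assume that $\rho\leq1$ and that $L$ is large. Let $\delta=(\rho-\rho_c)/2$, and take $\epsilon$ from Lemma~\ref{lem:obstruction} at density $\rho-\delta$. Write $\psi=\psi_\eta$ and $m=m_\eta$. Choose a constant $R'$ with $R'L^2\geq(R+1)L^2+\max\psi$. Apply Lemma~\ref{lem:net} with $\delta$, $\epsilon$, and $R'$, taking $k$ so large that also
\begin{equation}\label{eq:k}
2(1-\epsilon)^{\floor{k/3}\delta/16}\leq e^{-C_1-1}.
\end{equation}
For $\ell\in\Lambda$ we have $\ell^2\geq L^{9/5}$ and $cL^{1/20}\leq n_\ell\leq L^{1/10}$.

\emph{A fixed shape is unlikely.} Fix $\ell\in\Lambda$ and $f\in\mathcal F_\ell$, and define the deterministic functions
\[
F=\psi+f,\qquad g=\max\bigl(\floor{F-\epsilon\ell^2/4},0\bigr).
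\]
Call a block \emph{eligible} if $\Delta f\geq-\delta$ and $F\geq-\epsilon\ell^2/8$ throughout it. On an eligible block we have $\abs{F-g}\leq\epsilon\ell^2/4+1$ and
\[
\eta^g+\Delta(F-g-Z_g)=\eta+\Delta\psi+\Delta f\geq\rho-\delta .
\]
By Lemma~\ref{lem:noise}, $\abs{Z_g}\leq L^{8/5}$ on $\TT$ except with probability $C\exp(-cL^{1/5})$. When this bound holds, $\eta^g$ is $(\rho-\delta,\epsilon)$-heavy on every translate of $Q_\ell$ inside an eligible block.

Fix $\floor{k/3}$ disjoint translates of $Q_\ell$ in each block. Say that a block \emph{settles} if on each of its translates $\eta^g$ has a stable odometer bounded by $\epsilon\ell^2$ for the instructions above $g$. Condition on the instructions up to $g$, and suppose that $\abs{Z_g}\leq L^{8/5}$. Distinct translates use independent instructions. By Lemma~\ref{lem:obstruction}, the eligible blocks settle independently, each with probability at most $(1-\epsilon)^{\floor{k/3}}$.

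Let $E_{\ell,f}$ be the event that at least $\delta n_\ell/16$ eligible blocks settle. Summing over the at most $2^{n_\ell}$ sets of blocks and using \eqref{eq:k}, we get
\[
\P(E_{\ell,f})\leq e^{-(C_1+1)n_\ell}+C\exp(-cL^{1/5}).
\]
The union of these events over $\ell\in\Lambda$ and $f\in\mathcal F_\ell$ therefore has probability at most $C\exp(-cL^{1/20})$.

\emph{The true odometer has one of these shapes.} Suppose that $\max m\leq RL^2$. By Lemma~\ref{lem:noise}, at a cost of $C\exp(-cL^{1/5})$ in probability, we may also suppose that $\abs{Z_m}\leq L^{8/5}$. The function $W=m+Z_m-\psi$ satisfies $\abs W\leq R'L^2$. Its Laplacian is $\eta^m-N/L^d\in[-1,1]$, where $N$ is the number of particles. Take $\ell$ and $f$ from Lemma~\ref{lem:net}, and consider a block on which \eqref{eq:approx} holds. There,
\[
\abs{m-F}\leq L^{8/5}+\epsilon\ell^2/10\leq\epsilon\ell^2/8 .
\]
Since $m\geq0$, the block is eligible. Moreover, on this block $0\leq m-g\leq\epsilon\ell^2$, and $m-g\geq1$ wherever $g\geq1$. By (S3), the restrictions of $m-g$ show that the block settles. Thus $E_{\ell,f}$ occurs, and the proposition follows.
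\end{proof}

\appendix

\section{Notation and definitions}\label{sec:notation}

We follow \cite{Rol20,HJJ24a}, except that we allow negative particle counts and define stability by an inequality.

\begin{description}
\item[Domains] Let $Q_\ell=\{-\ell,\dots,\ell\}^d$. A domain $D$ is either the torus $\TT$, of \emph{size} $L$, or a box $z+Q_\ell$, of size $\ell$. Its interior $D^\circ$ is $\TT$ or $z+Q_{\ell-1}$, respectively, and $\partial D=D\setminus D^\circ$.

\item[Differences] Let $\kappa=1/(2d(1+\lambda))$ and $\Delta f(x)=\kappa\sum_{y\sim x}(f(y)-f(x))$. The symbol $\nabla^j$ denotes any composition of $j$ unit differences in coordinate directions. We write $\osc f=\max f-\min f$.

\item[Instructions] Each site carries an infinite stack of instructions, all independent. An instruction is \Sleep\ with probability $\lambda/(1+\lambda)$, and is a jump to any given neighbor with probability $\kappa$. \emph{Toppling} a site executes its next instruction. This is \emph{legal} if the site holds an active particle. A \Sleep\ instruction has no effect at a site with two or more particles.

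\item[Odometers] An odometer on $D$ is a function $u\colon D\to\{0,1,2,\dots\}$. A signed configuration on $D$ is a function $\sigma\colon D^\circ\to\ZZ$. For $x\in D^\circ$, let $\sigma^u(x)$ be $\sigma(x)$ plus the number of jumps into $x$ minus the number of jumps out of $x$, counted among the first $u(y)$ instructions at each site $y$.

\item[Stable odometers] The odometer $u$ is stable for $\sigma$ on $D$ if
\begin{equation}\label{eq:stable}
\sigma^u(x)\leq\1\{u(x)\geq1\text{ and instruction number $u(x)$ at $x$ is }\Sleep\}
\end{equation}
for all $x\in D^\circ$. As in \cite{HJJ24b}, nothing is required on $\partial D$.

\item[Instructions above $g$] These are the stacks that remain after deleting the first $g(x)$ instructions at each site $x$.

\item[True odometers] For an active configuration $\eta$ on $\TT$, let $m_\eta$ be the odometer of a legal sequence that stabilizes it. For an active configuration on $\ZZ^d$ and a finite set $V$, let $m_V$ be the odometer of a legal sequence in $V$ that leaves no active particle in $V$. These satisfy \eqref{eq:stable} on $\TT$ and on $V$, respectively.

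\item[Explorations] An exploration reads instructions one at a time from the tops of the stacks, legally or not. It chooses the next site, and decides when to stop, using only what it has read. If it stops almost surely with odometer $g$, then the instructions above $g$ have the original law and are independent of those read. Examples are stabilizations, runs of the wake chain, and the reading of a deterministic odometer.
\end{description}

The following properties are immediate from \eqref{eq:stable}.
\begin{itemize}
\item[(S1)] An odometer that is stable for $\sigma$ is stable for every $\widetilde\sigma\leq\sigma$.
\item[(S2)] Suppose that $v(x)=u(x)$ and that $v\leq u$ at the neighbors of $x$. If $u$ satisfies \eqref{eq:stable} at $x$, then so does $v$.
\item[(S3)] If $w$ is stable for $\sigma^g$ with the instructions above $g$, then $g+w$ is stable for $\sigma$. The converse holds provided that $w\geq1$ wherever $g\geq1$.
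\end{itemize}

\section{Background results}\label{sec:tools}

We quote the following facts.
\begin{itemize}
\item[(F1)] \emph{Abelian property} \cite[Section~2.2]{Rol20}. All legal sequences in a finite set that stabilize it have the same odometer and final configuration. On $\TT$, such a sequence exists almost surely when there are at most $L^d$ particles.
\item[(F2)] \emph{Phase transition} \cite{RS12,RSZ19}. For an i.i.d.\ Bernoulli$(\rho)$ configuration of active particles on $\ZZ^d$, let $m=\sup_Vm_V$. Almost surely, $m(0)<\infty$ if $\rho<\rho_c$, and $m(0)=\infty$ if $\rho>\rho_c$.
\item[(F3)] \emph{Standard random walk estimates.} On $\ZZ^d$ and $\TT$ we have $\|\nabla^je^{t\Delta}f\|_\infty\leq Ct^{-j/2}\|f\|_\infty$ for $j\leq3$. On $\ZZ^d$ the kernel of $e^{t\Delta}$ is at most $Ct^{-d/2}$. On $\TT$ we have $\osc f\leq CL^2\|\Delta f\|_\infty$. Let $G$ be the Green function of $-\Delta$ on a domain of size $\ell$, taken to vanish off the interior for a box and to have mean zero for the torus. Then $G(x,x)\leq C\ell$. For a box, $0\leq G(x,y)\leq G(x,x)$ and $\sum_yG(x,y)\leq C\ell^2$.
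\end{itemize}

The first lemma is a variant of the least-action principle of \cite[Lemma~2.3]{HJJ24a}.

\begin{lemma}\label{lem:lap}
Let $\sigma$ be a configuration of active particles.
\begin{enumerate}
\item[(a)] Let $\beta$ be stable for $\sigma$ on $D$. If the odometer of a legal sequence is at most $\beta$ on $\partial D$, then it is at most $\beta$ on $D$.
\item[(b)] Let $\sigma$ be $\{0,1\}$-valued and let $\beta_1<\dots<\beta_t$ be a ladder for it on $\TT$. Run the wake chain from the corresponding sleeping state, with each step continuing through the same stacks. Then the total odometer of the first $t$ steps is at most $\beta_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the first toppling that would take the odometer above $\beta$, say at $x\in D^\circ$. Just before it, the odometer $u$ satisfies $u\leq\beta$ and $u(x)=\beta(x)$. So $1\leq\sigma^u(x)\leq\sigma^\beta(x)$. By \eqref{eq:stable}, there is exactly one particle at $x$, and the last instruction executed there was \Sleep. The site was occupied when that instruction was executed, and no particle has left since. Hence the particle was alone then, and no particle has arrived since. It is asleep, so the toppling is not legal.

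(b) Use induction on $t$, the case $t=1$ being (a). If the first $t-1$ steps have odometer at most $\beta_{t-1}<\beta_t$, then instruction number $\beta_t(x)$ at $x$ can only be executed after the $t$th waking. The argument for (a) then applies to step $t$.
\end{proof}

\begin{lemma}\label{lem:noise}
Let $D$ be a domain of size $\ell$. For each odometer $u$ on $D$ there is a function $Z_u$, vanishing on $\partial D$ and determined by the instructions up to $u$, such that for every $\sigma$,
\[
\sigma^u=\sigma+\Delta(u+Z_u)\quad\text{on }D^\circ.
\]
For any exploration and any $M\geq1$, the probability that at some time its odometer satisfies both $\max u\leq M$ and $\max\abs{Z_u}>\ell^{8/5}/4$ is at most $C\ell^d\exp(-c\ell^{11/5}/M)$.
\end{lemma}

\begin{proof}
To an instruction at $y$ with destination $y'$, where $y'=y$ for \Sleep, associate the function $\1_{y'}-\1_y-\Delta\1_y$. It has expectation zero and its values sum to zero. Let $X_u$ be the sum of these functions over the instructions up to $u$, so that $\sigma^u=\sigma+\Delta u+X_u$. Then $Z_u(x)=-\sum_yG(x,y)X_u(y)$ satisfies the identity.

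Fix $x\in D^\circ$. Along an exploration, $Z_u(x)$ is a martingale. An instruction at $y$ changes it by at most $2c_y$, where $c_y=\max_{y'\sim y}\abs{G(x,y')-G(x,y)}$. Summation by parts gives $\sum_yc_y^2\leq CG(x,x)\leq C\ell$. While $u\leq M$, the squares of these predictable bounds on the increments thus sum to at most $CM\ell$. Apply the maximal form of the Azuma--Hoeffding inequality and sum over $x$.
\end{proof}

\begin{lemma}\label{lem:bernoulli}
Let $\sigma$ be i.i.d.\ Bernoulli$(\rho)$. With probability at least $1-C\exp(-c\ell^{1/5})$, there is $\psi\colon Q_\ell\to[0,\ell^{8/5}]$ with $\sigma+\Delta\psi=\rho$ on $Q_\ell^\circ$.
\end{lemma}

\begin{proof}
Take $\psi(x)=\ell^{8/5}/2+\sum_yG(x,y)(\sigma(y)-\rho)$. By (F3), $\sum_yG(x,y)^2\leq C\ell^3$. Apply Hoeffding's inequality and sum over $x$.
\end{proof}

The last lemma is a quantitative, finite-volume form of the embedding in \cite{RSZ19}.

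\begin{lemma}\label{lem:steer}
Let $D$ be a domain of size $\ell$. Suppose that signed configurations $\sigma,\sigma'$ satisfy $\sigma+\Delta\chi\leq\sigma'$ on $D^\circ$, with equality if $D$ is the torus, and that $\osc\chi\leq R\ell^2$. There is an exploration whose final odometer $g$ satisfies
\[
\sigma^g\leq\sigma'\qquad\text{and}\qquad g\leq\osc\chi+\ell^{8/5}
\]
with probability at least $1-C\exp(-c\ell^{1/5})$, where $c$ and $C$ depend on $R$. On the torus, the first inequality forces $\sigma^g=\sigma'$.
\end{lemma}

\begin{proof}
Writing $g$ for the current odometer, repeatedly read an instruction at a site $x\in D^\circ$ with $\sigma^g(x)>\sigma'(x)$. Stop when there is no such site, or when $\max g>\osc\chi+\ell^{8/5}$. At all times $\sigma^g\geq\sigma'$ on $\{g>0\}$, and so
\[
\Delta(g+Z_g-\chi)\geq\sigma^g-\sigma'\geq0\quad\text{on }\{g>0\}.
\]
The set $\{g=0\}$ is never empty. For a box it contains $\partial D$. On the torus $\sigma^g$ and $\sigma'$ have equal sums, so whenever an instruction is read, some other site has $\sigma^g<\sigma'$ and has never been used. The maximum principle now gives $g\leq\osc\chi+2\max\abs{Z_g}$. By Lemma~\ref{lem:noise}, with the stated probability the second stopping condition is never met.
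\end{proof}

\end{document}
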